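\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Uu}{\mathcal U}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\KK}{\mathfrak K}
\newcommand{\cc}{\mathfrak c}
\newcommand{\nn}{\mathfrak n}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\les}{\lesssim}
\newcommand{\tou}{\rightsquigarrow}
\newcommand{\tn}[1]{[\![#1]\!]}
\DeclareMathOperator{\avg}{avg}
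\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\begin{abstract}
Mourrat and Weber proved that the near-critical Glauber dynamics of the two-dimensional Ising--Kac model converges to the dynamic $\Phi^4_2$ model, provided that the initial fluctuation fields converge in a Besov space of regularity just below zero. We remove this hypothesis. For arbitrary initial spins, the fluctuation field converges in law if and only if the deterministic mean-field evolution of the initial data converges. The possible limits correspond one-to-one to the solutions of $\partial_tu=\Delta u-u^3/3$ on $(0,\infty)\times\T^2$.

We then strengthen weak convergence to a local limit theorem. It gives the asymptotics of every transition probability of the spin system, uniformly in the initial and final configurations and in macroscopic times bounded away from zero. The convergence of the spectrum and the asymptotics of the mixing time follow, throughout the critical window.
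\end{abstract}

\title[The dynamic Ising--Kac model from arbitrary data]{The two-dimensional dynamic Ising--Kac model from arbitrary initial data: convergence to $\Phi^4_2$ and a local limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This article describes the near-critical Glauber dynamics of the Ising--Kac model started from an arbitrary spin configuration. The relevant continuum model is the dynamic $\Phi^4_2$ equation
\begin{equation}\label{e:SPDE}
\partial_tX=\Delta X-\tfrac13X^{:3:}+AX+\sqrt2\,\xi
\end{equation}
on $\T^2=\mathbb R^2/2\mathbb Z^2$, with $A\in\mathbb R$ and space-time white noise $\xi$. The cube is renormalised following Da Prato and Debussche \cite{dPD}, with the normalisation of \cite[Section 3]{MW}. Solutions exist for all times \cite{MW2}.

In the Ising--Kac model, spins interact over a distance $\ga^{-1}\gg1$. After the one-dimensional results \cite{BPRS,FR} and a conjecture in \cite{GLP}, Mourrat and Weber \cite{MW} proved that the rescaled local magnetisation $X_\ga$ converges in law to the solution of \eqref{e:SPDE}. They assume that $X_\ga(0)$ converges in $\Cc^{-\nu}$ for a small $\nu>0$. For a general configuration, however, $X_\ga(0)$ can be as large as $\ga^{-1}$. The assumption thus excludes the all-plus configuration, and any configuration with a non-zero macroscopic magnetisation profile.

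Their theorem has been extended to other spin spaces \cite{SW,Ib}, to three dimensions \cite{GMW} and to the Sierpi\'nski gasket \cite{CY}, again for convergent initial fields. The work closest to ours is that of Hairer and Iberti \cite{HI}. They adapted the dissipative bounds of Tsatsoulis and Weber \cite{TW} to the spin system and proved that its Gibbs measures converge. These are all theorems on weak convergence of the field, and they do not control the spin configuration in total variation. For \eqref{e:SPDE} itself, the strong Feller property and exponential mixing were proved in \cite{TW}. For the Curie--Weiss model in its critical window, the order of the mixing time was found in \cite{LLP,DLP}.

We improve the theorem of \cite{MW} in both its hypothesis and its conclusion. Theorem~\ref{t:main} replaces the hypothesis by a necessary and sufficient condition, which every sequence of configurations satisfies along a subsequence. Theorem~\ref{t:llt} gives the asymptotics of each entry of the transition matrix.

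The first proof adapts the decomposition of \cite{dPD}. We linearise around the deterministic mean-field evolution instead of around zero, and the remainder is then small at small times for all initial data. The theorem of \cite{MW} is used, for smooth data only, to identify the limit. The second proof uses coupling by change of measure, in the spirit of \cite{ATW}, and derives ultracontractivity from Harnack inequalities, in the spirit of \cite{RW}. To make the coupling cheap enough, we use Nelson's observation \cite{Ne} that Wick powers are bounded below up to a logarithm and a small high-frequency error.

\subsection{Structure of the article}
The results are stated in Section~\ref{s:setting}. Section~\ref{s:mf} treats the mean-field equation. Sections~\ref{s:lin} and~\ref{s:nonlin} expand the spin field around it. Theorem~\ref{t:main} is proved in Section~\ref{s:stab} and Theorem~\ref{t:llt} in Section~\ref{s:llt}. Section~\ref{s:kernels} and Appendix~\ref{s:besov} collect deterministic estimates that are used throughout.

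\subsection{Notation}
The parameter $\ga$ is always small, limits are taken along an arbitrary sequence $\ga\to0$, and $L=\log\ga^{-1}$. Constants $C<\infty$ and $\delta>0$ may change from line to line. They \emph{never depend on $\ga$ or on the initial configuration}. We write $a\les b$ for $a\le Cb$.

For a random variable $Y$ and a number $a>0$, we write $Y\prec a$ if $\|Y\|_{L^p(\P)}\le Cp^Ca$ for all $p\ge2$. Equivalently, $\P[|Y|>Ra]\le C\exp(-R^\delta)$ for all $R\ge1$. Such bounds can be multiplied and integrated. The maximum of $m\ge2$ variables that are each $\prec a$ is $\prec a\log^Cm$.

\section{Setting and main results}\label{s:setting}

We take the model of \cite{MW} and write it in macroscopic coordinates. Let $N=\lfloor\ga^{-2}\rfloor$, $\eps=2/(2N+1)$ and $\Lambda=\eps\mathbb Z^2/2\mathbb Z^2\subset\T^2$. On $\Lambda$ we use $\langle f,g\rangle=\eps^2\sum_xf(x)g(x)$ and the corresponding norms $\|\cdot\|_p$. Kernels of operators are taken with respect to this pairing.

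Let $\KK\colon\mathbb R^2\to[0,1]$ be radial, of class $\Cc^2$ and supported in $B(0,3)$, with $\int\KK=1$ and $\int\KK(x)|x|^2dx=4$. Let $\ka_\ga$ be the probability on $\mathbb Z^2\setminus\{0\}$ proportional to $\KK(\ga\,\cdot)$, and set
\[
Kf(x)=\sum_k\ka_\ga(k)f(x+\eps k),\qquad\Delta_\ga=\ga^{-2}(K-1),\qquad P_t=e^{t\Delta_\ga}.
\]
We write $k_t$ for the convolution kernel of $P_tK$, and $\hat K(\omega)$ for the eigenvalue of $K$ on $e^{i\pi\omega\cdot x}$. The Gibbs measure on $\{-1,1\}^\Lambda$ is $\pi_\ga(\si)\propto\exp(\frac\beta2\sum_x\si(x)K\si(x))$, where
\[
\beta=1+\ga^2(\cc+A),\qquad\cc=\frac14\sum_{\omega\in\{-N,\dots,N\}^2\setminus\{0\}}\frac{|\hat K(\omega)|^2}{\ga^{-2}(1-\hat K(\omega))}.
\]
The constant $\cc$ is of order $L$, so that $1\le\beta\le2$.

\subsection{Rescaled dynamics}
Put $X=X_\ga=\ga^{-1}K\si$ and $F_\beta(z)=\ga^{-1}\tanh(\beta\ga z)$. Each site $x$ carries a Poisson clock of rate $\ga^{-2}$. When it rings, $\si(x)$ is resampled with mean $\ga F_\beta(X(x))$. This is the Glauber dynamics sped up by $\ga^{-2}$. Its semigroup $S_t$ is reversible for $\pi_\ga$, so
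\[
p^\ga_t(\si,\si')=S_t(\si,\si')/\pi_\ga(\si')
\]
is symmetric. With $W(\cdot,x)$ the martingale part of $\ga^{-1}\si(\cdot,x)$, we have
\begin{gather}
dX=\ga^{-2}\big(KF_\beta(X)-X\big)dt+K\,dW,\label{e:X}\\
\ga^{-2}(F_\beta(z)-z)=(\cc+A)z-\tfrac13z^3+O\big(\ga^2L(1+|z|)^5\big).\label{e:taylor}
\end{gather}

The \emph{mean-field evolution} of a configuration $\si_\ga$ is the solution of
\begin{equation}\label{e:mf}
\partial_tu_\ga=\ga^{-2}\big(KF_1(u_\ga)-u_\ga\big),\qquad u_\ga(0)=\ga^{-1}K\si_\ga.
\end{equation}
This is a lattice version of the mesoscopic equation of \cite{DOPT} at $\beta=1$. Let $\Uu$ be the set of all classical solutions of
\begin{equation}\label{e:pde}
\partial_tu=\Delta u-\tfrac13u^3\qquad\text{on }(0,\infty)\times\T^2,
\end{equation}
with the topology of locally uniform convergence. No initial condition is imposed. The maximum principle gives $|u(t)|\le(3/2t)^{1/2}$, so $\Uu$ is compact. For smooth $\psi$, we write $u^\psi\in\Uu$ for the solution started from $\psi$.

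We write $\si_\ga\tou u$ if $\max_\Lambda|u_\ga(t)-u(t)|\to0$ locally uniformly in $t>0$. We will see in Section~\ref{s:mf} that \emph{every sequence of configurations has a subsequence with $\si_\ga\tou u$ for some $u\in\Uu$, and that every $u\in\Uu$ arises in this way}.

As in \cite{MW}, functions on $\Lambda$ are extended to $\T^2$ by trigonometric interpolation, and $\Cc^{-\nu}$ is the closure of the smooth functions in $B^{-\nu}_{\infty,\infty}$. The proofs use the lattice norms $|\cdot|_\alpha$ and $|\cdot|_{-\nu}$ of Appendix~\ref{s:besov}, with the fixed exponents $\alpha=\frac18$ and $\ka=\frac1{32}$.

\subsection{Main results}
We first recall \cite[Theorem 2.1]{MW}. Let $\nu>0$ be small. Suppose that $X_\ga(0)\to\psi$ in $\Cc^{-\nu}$, and that $X_\ga(0)$ and $\psi$ are bounded in $\Cc^{-\nu'}$ for some $\nu'<\nu$. Then $X_\ga$ converges in law, in the Skorokhod space $\mathcal D(\mathbb R_+,\Cc^{-\nu})$, to the solution of \eqref{e:SPDE} started from $\psi$.

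For general data, $X_\ga(0)$ has no limit. We therefore fix any $\nu>0$ and say that $X_\ga$ \emph{converges} if it converges in law in $\mathcal D([a,b],\Cc^{-\nu})$ for all $0<a<b$.

\begin{theorem}\label{t:main}
There is a unique continuous map $u\mapsto\bQ^u$ from $\Uu$ to the probability measures on $\Cc((0,\infty),\Cc^{-\nu})$ such that, for smooth $\psi$, $\bQ^{u^\psi}$ is the law of the solution of \eqref{e:SPDE} started from $\psi$. This map is injective.

Let $\si_\ga$ be arbitrary initial configurations. Then $X_\ga$ converges if and only if $\si_\ga\tou u$ for some $u\in\Uu$. In that case the limit $X$ has law $\bQ^u$, and $X_\ga-u_\ga$ converges in law in $\mathcal D(\mathbb R_+,\Cc^{-\nu})$ to $X-u$, extended by $0$ at time $0$.
\end{theorem}

The criterion is deterministic and can be checked in concrete cases.

\begin{corollary}\label{c:ex}
\textup{(a)} Let $\nu<\frac13$, or let $\KK$ be smooth and $\nu<\frac23$. If $X_\ga(0)\to\psi$ in $\Cc^{-\nu}$, then $X_\ga$ converges to the solution of \eqref{e:SPDE} started from $\psi$, that is, to the limit of the solutions started from smooth approximations of $\psi$.

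\textup{(b)} The exponent $\frac23$ is sharp. There are configurations for which $X_\ga(0)\to0$ in $\Cc^{-2/3}$, while $X_\ga$ converges to the solution started from a non-zero constant.

\textup{(c)} Let $\T^2$ be the disjoint union of two open sets $\Omega_\pm$ and a set $\Gamma$ whose $\rho$-neighbourhood has area $O(\rho)$. Suppose that on each compact subset of $\Omega_\pm$, the function $\pm K\si_\ga$ is bounded below by a positive constant for small $\ga$. Then $X_\ga$ converges, and the limit depends only on $(\Omega_+,\Omega_-)$.
\end{corollary}

The limit in (c) is the $\Phi^4_2$ dynamics started from $\pm\infty$ on $\Omega_\pm$. The all-plus configuration corresponds to $\Omega_+=\T^2$.

Let $\mu$ be the $\Phi^4_2$ measure, which is the unique invariant probability measure of \eqref{e:SPDE} \cite{dPD,TW}.

\begin{theorem}\label{t:llt}
For $t>0$ and $u\in\Uu$, the law of $X(t)$ under $\bQ^u$ has a bounded density $f^u_t$ with respect to $\mu$. The function $p_t(u,u')=\int f^u_{t/2}f^{u'}_{t/2}\,d\mu$ is continuous and strictly positive on $(0,\infty)\times\Uu^2$. If $\si_\ga\tou u$ and $\si'_\ga\tou u'$, then for every $t_0>0$,
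\[
S_t(\si_\ga,\si'_\ga)=(1+o(1))\,p_t(u,u')\,\pi_\ga(\si'_\ga)\qquad\text{uniformly in }t\ge t_0.
\]
\end{theorem}

\begin{corollary}\label{c:mix}
\textup{(a)} The generator of \eqref{e:SPDE} has discrete spectrum in $L^2(\mu)$. For every $j$, the $j$-th largest eigenvalue of the generator of $S_t$, counted with multiplicity, converges to that of \eqref{e:SPDE}.

\textup{(b)} For every $t>0$,
\[
\max_\si\|S_t(\si,\cdot)-\pi_\ga\|_{\rm TV}\longrightarrow d(t):=\max_{u\in\Uu}\tfrac12\|f^u_t-1\|_{L^1(\mu)},
\]
and $d$ is a decreasing homeomorphism from $(0,\infty)$ to $(0,1)$. Hence the Glauber dynamics with rate-one clocks has $\eta$-mixing time $(1+o(1))\,d^{-1}(\eta)\,\ga^{-2}$ for every $\eta\in(0,1)$. In particular, it has no cutoff.
\end{corollary}

\begin{remark}
The parameter $A$ is arbitrary. The macroscopic torus is fixed, and we obtain neither rates of convergence nor bounds that are uniform in the volume.
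\end{remark}

\section{Analysis of the mean-field equation}\label{s:mf}

Since $K$ preserves positivity, an equation $\partial_tf=\ga^{-2}(K\Phi(f)-f)+e$ satisfies the comparison principle whenever $\Phi=\Phi(t,x,z)$ is non-decreasing and Lipschitz in $z$. As $0\le F_1'\le1$, any two solutions of the equation in \eqref{e:mf} satisfy
\begin{equation}\label{e:contr}
(u_\ga-u'_\ga)_+(t)\le P_{t-s}(u_\ga-u'_\ga)_+(s),\qquad s\le t.
\end{equation}
In particular, \eqref{e:mf} is a contraction in the supremum norm. So is \eqref{e:pde}.

\begin{lemma}\label{l:u}
We have
\begin{equation}\label{e:ubound}
\|u_\ga(t)\|_\infty\les(t+\ga^2)^{-1/2},\qquad|u_\ga(t)|_\alpha\les(t\wedge1)^{-9/16}.
\end{equation}
Every sequence $\si_\ga$ has a subsequence along which $\si_\ga\tou u$ for some $u\in\Uu$.
\end{lemma}

\begin{proof}
Since $\tanh z\le z-z^3/5$ on $[0,1]$, the spatially constant solution started from $\ga^{-1}$ satisfies $y'\le-y^3/5$. Comparison gives the first bound. Next, $\partial_tu_\ga=\Delta_\ga u_\ga+K\,O(|u_\ga|^3)$. Duhamel's formula from time $t-(t\wedge1)/2$ and \eqref{e:smooth} give the second bound. Duhamel's formula also gives asymptotic equicontinuity in time, because $\|P_hf-f\|_\infty\les(h+\ga^2)^{\alpha/2}|f|_\alpha$. So subsequential limits exist. As $\Delta_\ga\varphi\to\Delta\varphi$ for smooth $\varphi$, they are locally bounded weak solutions of \eqref{e:pde}, hence classical ones.
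\end{proof}

\begin{lemma}\label{l:attain}
For smooth $\psi$, there are configurations with $\|X_\ga(0)-\psi\|_\infty\to0$, and they satisfy $\si_\ga\tou u^\psi$. For every $u\in\Uu$, there are configurations with $\si_\ga\tou u$.
\end{lemma}

\begin{proof}
Enumerate a row of $\Lambda$ as $x_1,\dots,x_{2N+1}$ and let $s_i=\sum_{l\le i}(1+\ga\psi(x_l))/2$. Set
\[
\si(x_i)=2\big(\lfloor s_i+U\rfloor-\lfloor s_{i-1}+U\rfloor\big)-1,
\]
with $U$ uniform on $[0,1]$ and independent for different rows. Then $\si-\ga\psi$ is centred, and its partial sums along a row are bounded by $2$. By summation by parts, each row contributes $O(\ga^2)$ to $K(\si-\ga\psi)(x)$, and only $O(\ga^{-1})$ rows contribute. Hoeffding's inequality gives $\|K(\si-\ga\psi)\|_\infty\les\ga^{3/2}L^{1/2}$ with positive probability. Thus $\|X_\ga(0)-\psi\|_\infty\to0$ for a suitable choice.

The function $u^\psi$ solves the equation in \eqref{e:mf} up to an error $o(1)$, so contraction gives $\si_\ga\tou u^\psi$. For general $u$, note that $u^{u(s)}=u(s+\cdot)\to u$ as $s\to0$, and take a diagonal sequence.
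\end{proof}

\begin{lemma}\label{l:sub}
Let $0<\nu<\frac23$. For $\psi\in\Cc^{-\nu}$, there is a unique $u^\psi\in\Uu$ with $\|u^\psi(t)-e^{t\Delta}\psi\|_\infty\to0$ as $t\to0$, and it depends continuously on $\psi$. If $|X_\ga(0)|_{-\nu}$ is bounded and $X_\ga(0)\to\psi$ as distributions, then $\si_\ga\tou u^\psi$.
\end{lemma}

\begin{proof}
Uniqueness follows from contraction. By \eqref{e:smooth}, $\|P_tX_\ga(0)\|_\infty\le R(t+\ga^2)^{-\nu/2}$ for some $R$. Also $\|u_\ga(t)-P_tX_\ga(0)\|_\infty\le\int_0^t\|u_\ga\|_\infty^3$. A continuity argument bounds this integral by $CR^3t^{1-3\nu/2}$ for $t\le t(R)$. Hence every limit point $u$ of $u_\ga$ satisfies $\|u(t)-e^{t\Delta}\psi\|_\infty\le CR^3t^{1-3\nu/2}$, which proves the last claim. The same argument, applied to solutions of \eqref{e:pde} with data $\psi_i\to\psi$, gives existence and continuity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ex}, assuming Theorem~\ref{t:main}]
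(a) By \eqref{e:convert} and Lemma~\ref{l:sub}, it suffices to show that $\|X_\ga(0)\|_\infty\les\ga^{-\nu'}$ for some $\nu'\in[\nu,\frac23)$. All frequencies are $O(\ga^{-2})$, so this holds with $\nu'=2\nu$ if $\nu<\frac13$.

Now let $\KK$ be smooth. Restoring the weight of $\ka_\ga$ at the origin changes $X_\ga(0)$ by $O(\ga)$, and the Fourier coefficients of the resulting kernel decay faster than any power of $|\ga\omega|$. Split $X_\ga(0)$ smoothly at frequency $\ga^{-1-\eta}$, with $\eta>0$ small. The high part is $O(\ga)$ and the low part is $O(\ga^{-(1+\eta)\nu})$, as required.

(b) We use the frequency interaction behind the norm inflation of Chevyrev, Oh and Wang \cite{COW}. Let $e_n=n^{2/3}(\cos\pi nx_1+\cos2\pi nx_1)$. We claim that for smooth $\psi$ and $a\in\mathbb R$,
\begin{equation}\label{e:shift}
u^{\psi+ae_n}\to u^{\psi-a^3/(24\pi^2)}\qquad(n\to\infty).
\end{equation}
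Let $z=ae^{t\Delta}e_n$, $f=u^{\psi+ae_n}-z$ and $\tau=n^{-3/2}$. Then $\int_0^\tau\|z\|_\infty^3$ is bounded and $\int_0^\tau(1+\|z\|_\infty^2)\to0$. By Duhamel's formula and a continuity argument, $f$ is bounded on $[0,\tau]$, and
\[
f(\tau)=\psi-\frac13\int_0^\tau e^{(\tau-s)\Delta}z^3(s)\,ds+o(1)
\]
uniformly. The non-constant modes of $z^3$ contribute $O(n^2\tau e^{-n^2\tau})$. The constant mode is $\frac34a^3n^2e^{-6\pi^2n^2s}$. Since $z(\tau)\to0$, contraction gives \eqref{e:shift}.

Apply \eqref{e:shift} $m$ times to $\psi_m=m^{-1/3}\sum_{i\le m}e_{n_i}$, with $1\ll n_1\ll\dots\ll n_m$. We can thus arrange that $u^{\psi_m}\to u^{-1/(24\pi^2)}$, while $\|\psi_m\|_{\Cc^{-2/3}}\les m^{-1/3}$. Lemma~\ref{l:attain}, \eqref{e:convert} and a diagonal argument produce the configurations.

(c) Let $y$ be the spatially constant solution of the equation in \eqref{e:mf} started from $a\ga^{-1}$, where $a\in(0,1]$. By comparison with bounded data, $y(t)\to(3/2t)^{1/2}$. Put $z=(y-u_\ga)_+$, so that $z(s)\les(s+\ga^2)^{-1/2}$.

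For $s\ge\ga^2$, an eighth moment bound shows that the walk generated by $\Delta_\ga$ travels further than $s^{1/4}$ within time $s$ with probability $O(s^2)$. Apply \eqref{e:contr} successively on $[0,\ga^2]$, $[\ga^2,2\ga^2]$, $[2\ga^2,4\ga^2],\dots$. This gives $z(t,x)\les t^{3/2}$ whenever $t\ge\ga^2$ and $z(0)=0$ on $B(x,Ct^{1/4})$. Moreover, $u_\ga\le y$ if $a=1$. Using symmetry, every limit point $u$ satisfies $u(t)\mp(3/2t)^{1/2}\to0$ as $t\to0$, locally uniformly on $\Omega_\pm$.

This property determines $u$, by the removability argument of Brezis and Friedman \cite{BF}. Indeed, if $u$ and $u'$ both have it, then $z=|u-u'|$ satisfies $\partial_tz\le\Delta z-z^3/12$ and vanishes at time $0$ off $\Gamma$. Let $O_\rho=\{t\le2\rho^2,\ \operatorname{dist}(x,\Gamma)\le3\rho\}$, which has volume $O(\rho^3)$. Take $0\le\varphi\le1$ vanishing near $\{0\}\times\Gamma$ and equal to $1$ off $O_\rho$, with $|(\partial_t+\Delta)\varphi^3|\les\rho^{-2}\varphi$. Testing with $\varphi^3$ gives, for $t>2\rho^2$,
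\[
\int z(t)+\frac1{12}\int_0^t\!\!\int z^3\varphi^3\les\rho^{-2}\iint_{O_\rho}z\varphi\les\Big(\iint_{O_\rho}z^3\varphi^3\Big)^{1/3}.
\]
Hence $z\in L^3((0,t)\times\T^2)$. The right-hand side then tends to $0$ with $\rho$, so $z=0$.
\end{proof}

\section{Bounds for the linearised system}\label{s:lin}

In this section and the next, times lie in $[0,1]$ and we write $u$ for $u_\ga$. For predictable $\varphi$, the martingale $\int\langle\varphi,dW\rangle$ has jumps at most $C\ga^3\|\varphi\|_\infty$. Its predictable quadratic variation is
\begin{equation}\label{e:qv}
2\int\langle\varphi^2,\rho\rangle\,dr,\qquad\rho=\eps^2\ga^{-4}\big(1-\si\,\ga F_\beta(X)\big)=1+O(\ga^2+\ga|X|).
\end{equation}
We use the Burkholder--Rosenthal inequality
\[
\|\sup|M|\|_{L^p}\le Cp\big(\|\langle M\rangle^{1/2}\|_{L^p}+\|\sup|\Delta M|\|_{L^p}\big),\qquad p\ge2,
\]
for martingales started at $0$. The constant is given by \cite{Hi}, and continuous time follows by approximation as in \cite[Lemma B.1]{MW}. Thus
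\begin{equation}\label{e:bdg}
\Big(\int\|\varphi_r\|_2^2dr\Big)^{1/2}+\ga^3\sup_r\|\varphi_r\|_\infty\prec a\quad\Longrightarrow\quad\sup_t\Big|\int_0^t\langle\varphi,dW\rangle\Big|\prec a.
\end{equation}

Suprema in time are handled as follows. Suppose that a field $Y$ jumps by $O(\ga)$ when a clock rings, and satisfies $\|\partial_tY\|_\infty\les\ga^{-2}\|Y\|_\infty+\ga^{-3}$ between rings. For $a\ge\ga$ and an interval $I\subset[0,1]$,
\begin{equation}\label{e:sup}
Y(t,x)\prec a\text{ uniformly on }I\times\Lambda\quad\Longrightarrow\quad\sup_I\|Y\|_\infty\prec aL^C.
\end{equation}
To see this, take the maximum over a time grid of mesh $\ga^{10}$. The number of rings between consecutive grid times is Poisson with mean $O(\ga^4)$, hence $\prec1$. For example, \eqref{e:k} and \eqref{e:bdg} show that $Z^0(t)=\int_0^tP_{t-r}K\,dW_r$ satisfies $\sup_t\|Z^0\|_\infty\prec L^C$.

We will also need \emph{forced} dynamics, in which a resampled spin has mean $\ga F_\beta(X)+\ga^3g$ for a predictable field $g$. This adds $Kg\,dt$ to \eqref{e:X}, and \eqref{e:bdg} remains valid for the new martingale $W$. The dynamics is unforced unless we say otherwise.

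\begin{lemma}\label{l:crude}
For any force with $\|g\|_\infty\le L$, we have $\sup_{\ga/2\le t\le1}\ga\|X(t)\|_\infty\prec\ga^{1/3}L^C$.
\end{lemma}

\begin{proof}
Let $z=\sup_t\|Z^0\|_\infty$. Since $\ga|X|\le1$, we may assume that $\ga z\le1$. The function $f=X-Z^0$ solves $\partial_tf=\ga^{-2}(K(F_\beta(X)-Z^0)-f)+Kg$. So $m=\ga(\|f\|_\infty+z)$, which is at most $3$, satisfies
\[
\ga^2m'\le\tanh(\beta m)-m+2\ga z+\ga^3L\le-\delta m^3+C(\ga z+\ga^2L).
\]
Hence $m(t)\les\ga t^{-1/2}+(\ga z+\ga^2L)^{1/3}$.
\end{proof}

We now linearise around $u$. Write $F_1'(u)=1-\ga^2q$. By \eqref{e:ubound}, $0\le q\les(t+\ga^2)^{-1}$. Let $P^u_{t,r}$ be the propagator of $\partial_tf=\Delta_\ga f-K(qf)$, and let $k^u_{t,r}(x,y)$ be the kernel of $P^u_{t,r}K$. These objects are deterministic. By comparison, $0\le P^u_{t,r}\le P_{t-r}$ entrywise, so
\begin{equation}\label{e:dom}
0\le k^u_{t,r}(x,y)\le k_{t-r}(x-y).
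\end{equation}
For a second solution $u'$, Duhamel's formula bounds $|k^u_{t,r}-k^{u'}_{t,r}|$ by $(\int_r^t\|q-q'\|_\infty)\,Kk_{t-r}$. Therefore
\begin{equation}\label{e:kdiff}
\|(k^u_{t,r}-k^{u'}_{t,r})(x,\cdot)\|_2\le\Big(1\wedge\int_r^t\|q-q'\|_\infty\Big)\|k_{t-r}\|_2.
\end{equation}
The linearised field is
\[
Z(t)=\int_0^tP^u_{t,r}K\,dW_r.
\]
As for $Z^0$, we have $\sup_t\|Z\|_\infty\prec L^C$. For $Q$ in the dyadic partition $\Qq_j$ of Appendix~\ref{s:besov}, \eqref{e:k} gives
\begin{equation}\label{e:kQ}
\big\|\avg_{x\in Q}k_s(x-\cdot)\big\|_2^2\le\big\|\avg_{x\in Q}k_s(x-\cdot)\big\|_\infty\les(s+4^{-j})^{-1}.
\end{equation}

\begin{lemma}\label{l:lin}
For deterministic $\varphi$ and fixed $\nu\in(0,1)$,
\[
\langle\varphi,Z(t)\rangle\prec(t^{1/2}+\ga^2)\|\varphi\|_2,\qquad|\varphi Z(t)|_{-\nu}\prec(t+\ga^2)^{\nu/4}\|\varphi\|_\infty.
\]
\end{lemma}

\begin{proof}
By \eqref{e:dom}, the integrand in $\langle\varphi,Z(t)\rangle$ is dominated by $P_{t-r}K|\varphi|$. Its $L^2$ norm is at most $\|\varphi\|_2$, and its supremum is at most $C\ga^{-1}\|\varphi\|_2$. So \eqref{e:bdg} gives the first bound. In the same way, \eqref{e:kQ} gives
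\[
\avg_Q(\varphi Z(t))\prec\|\varphi\|_\infty\big(\log^{1/2}(1+4^jt)+\ga\big)\les\|\varphi\|_\infty\big((4^jt)^{\nu/4}+\ga\big).
\]
The maximum over $Q\in\Qq_j$ costs a factor $(j+1)^C$. Multiply by $2^{-j\nu}$ and sum over $j$.
\end{proof}

Let $H_1(z,b)=z$, $H_2(z,b)=z^2-b$ and $H_3(z,b)=z^3-3bz$. Set
\[
Z^{:n:}=H_n(Z,\cc),\qquad b(t,x)=2\int_0^t\|k^u_{t,r}(x,\cdot)\|_2^2\,dr.
\]

\begin{proposition}\label{p:wick}
For $0<t\le1$ and $n\le3$, we have $|Z^{:n:}(t)|_{-\ka}\prec\log^C(2/t)$. If $t\ge\ga^{1/2}$, then $\|b(t)-\cc\|_\infty\les\log(2/t)$, and for $n=2,3$ and $Q\in\Qq_j$,
\begin{equation}\label{e:wick}
\avg_QH_n(Z(t),b(t))\prec\Big(\int_0^t\frac{\log^2(2/s)}{s+4^{-j}}\,ds\Big)^{1/2}+\ga^{1/4}.
\end{equation}
\end{proposition}

\begin{proof}
If $t<\ga^{1/2}$, then $L\les\log(2/t)$, and the bound on $\|Z\|_\infty$ suffices. So let $t\ge\ga^{1/2}$.

By \eqref{e:dom} and \eqref{e:c}, $b\le\cc+C$. Taking $u'=0$ in \eqref{e:kdiff} gives $\|k^u_{t,r}(x,\cdot)\|_2\ge(1-C\frac{t-r}t)\|k_{t-r}\|_2$ for $r\ge t/2$. Hence
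\[
b\ge2\int_0^{t/2}\|k_s\|_2^2\,ds-C\ge\cc-C\log(2/t).
\]

To prove \eqref{e:wick}, we freeze $t$, as in \cite[Section 4]{MW}. Let $R_r=\int_0^rP^u_{t,s}K\,dW_s$ and $b_r(x)=2\int_0^r\|k^u_{t,s}(x,\cdot)\|_2^2ds$. For each $x$, $R_r(x)$ is a martingale in $r$ with jumps $O(\ga)$. We have $R_r^2+b_r\prec\log(2/(t-r))$ and $\sup_r\|R_r\|_\infty\prec L^C$. With $[R]$ the sum of the squared jumps, It\^o's formula reads
\begin{align*}
dH_2(R,b)&=2R_-\,dR+d([R]-b),\\
dH_3(R,b)&=3H_2(R_-,b)\,dR+3R_-\,d([R]-b)+(\Delta R)^3.
\end{align*}
The martingale $[R]-\langle R\rangle$ has jumps $O(\ga^2)$ and quadratic variation $O(\ga^2L)$. Also $\sum|\Delta R|^3\les\ga[R]\prec\ga L$. By \eqref{e:qv} and Lemma~\ref{l:crude}, treating $r\le\ga$ separately, the total variation of $\langle R\rangle-b$ is at most
\[
2\int_0^t\|k_{t-r}\|_2^2\,\|\rho_r-1\|_\infty\,dr\prec\ga/t+\ga^{1/3}L^C.
\]
So all terms other than the $dR$ integrals are $\prec\ga^{1/4}$.

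The average over $Q$ of the $dR$ integral is $\int\langle\varphi,dW\rangle$, where
\[
\varphi_r(y)=n\avg_{x\in Q}H_{n-1}(R_{r-}(x),b_r(x))\,k^u_{t,r}(x,y).
\]
Minkowski's inequality and \eqref{e:dom} give $\varphi_r(y)\prec\log(2/(t-r))\avg_{x\in Q}k_{t-r}(x-y)$. Moreover, $\ga^3\sup_r\|\varphi_r\|_\infty\prec\ga L^C$. Now \eqref{e:bdg} and \eqref{e:kQ} give \eqref{e:wick}.

The right-hand side of \eqref{e:wick} is $O((j+1)^{3/2})$, so $|H_n(Z,b)|_{-\ka}\prec1$. It remains to write $Z^{:2:}=H_2(Z,b)+(b-\cc)$ and $Z^{:3:}=H_3(Z,b)+3(b-\cc)Z$, and to apply Lemma~\ref{l:lin}, which also covers $n=1$.
\end{proof}

\section{Analysis of the non-linear equation}\label{s:nonlin}

Define the remainder $v$ by $X=u+Z+v$. It is continuous in time, and $v(0)=0$.

\begin{proposition}\label{p:v}
Let $0<\tau\le1$. With probability at least $1-C\exp(-\tau^{-\delta})$, we have $|v(t)|_\alpha\le t^{1/8}$ for all $t\le\tau$.
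\end{proposition}

\begin{proof}
With $Y=Z+v$, we have
\[
\partial_tv=\Delta_\ga v-K(qv)+K\mathcal N,\qquad\mathcal N=\ga^{-2}\big(F_\beta(u+Y)-F_1(u)-F_1'(u)Y\big).
\]
Since $|F_1''(z)|\le2\ga^2|z|$, we always have $|\mathcal N|\les(L+Y^2)(|u|+|Y|)$. We use this for $t<\ga^{1/2}$. For $t\ge\ga^{1/2}$ we have $|u|\les\ga^{-1/4}$, and Taylor expansion as in \eqref{e:taylor} gives
\[
\mathcal N=A(u+Y)-uH_2(Y,\cc)-\tfrac13H_3(Y,\cc)+O(1+\ga|Y|^5).
\]
Here $H_2(Y,\cc)=Z^{:2:}+2Zv+v^2$ and $H_3(Y,\cc)=Z^{:3:}+3Z^{:2:}v+3Zv^2+v^3$.

By \eqref{e:ubound} and \eqref{e:prod}, as long as $|v(t)|_\alpha\le1$ we have $|\mathcal N(t)|_{-\ka}\les t^{-9/16}\Xi(t)$, where
\[
\Xi(t)=\begin{cases}L(1+\|Z(t)\|_\infty)^3,&t<\ga^{1/2},\\1+\ga\|Z(t)\|_\infty^5+\sum_{n\le3}|Z^{:n:}(t)|_{-\ka},&t\ge\ga^{1/2}.\end{cases}
\]
Proposition~\ref{p:wick} gives $\Xi(t)\prec\log^C(2/t)$, so $R=\|\Xi\|_{L^{32}(0,1)}\prec1$.

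We work up to the first time at which $|v|_\alpha=1$. By \eqref{e:schauder}, $v_1(t)=\int_0^tP_{t-s}K\mathcal N\,ds$ satisfies $|v_1(t)|_\alpha\les Rt^{1/4}$. We have the two representations
\[
v(t)=v_1(t)-\int_0^tP^u_{t,s}K(qv_1)\,ds=v_1(t)-\int_0^tP_{t-s}K(qv)\,ds.
\]
Since $q\les1/s$, the first gives $\|v(t)\|_\infty\les Rt^{1/4}$. The second and \eqref{e:smooth} then give $|v(t)|_\alpha\le CRt^{3/16}$. The claim follows on the event $CR<\tau^{-1/16}$.
\end{proof}

Set $\nn(X)=1+\sum_{n\le3}|H_n(X,\cc)|_{-\ka}$.

\begin{corollary}\label{c:down}
For $0<t\le1$, we have $\nn(X(t))\prec t^{-3}$.
\end{corollary}

\begin{proof}
Expand $H_n(Z+(u+v),\cc)$ in powers of $u+v$. By \eqref{e:ubound}, \eqref{e:prod} and Propositions~\ref{p:wick} and~\ref{p:v},
\[
\P\big[\nn(X(\tau))>C\tau^{-3}\big]\le C\exp(-\tau^{-\delta}).
\]
This holds for all initial configurations. By the Markov property at time $t-\tau$, it also holds with $X(t)$ in place of $X(\tau)$, for every $\tau\le t$.
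\end{proof}

The next lemma is our version of Nelson's lower bound. We write $\Var_Q$ and $\Cov_Q$ for the spatial variance and covariance over $Q$.

\begin{lemma}\label{l:nelson}
Let $\ga^{1/2}\le2^{-4j}\le t\le1$. With probability at least $1-C\exp(-2^{\delta j})$,
\begin{equation}\label{e:nelson}
\Var_QX(t)\ge\cc-C(j+1)\qquad\text{for all }Q\in\Qq_j.
\end{equation}
\end{lemma}

\begin{proof}
By the Markov property, we may take $t=2^{-4j}$. By Proposition~\ref{p:v}, we may restrict to the event $|v(t)|_\alpha\le1$. Lemma~\ref{l:lin} gives $\avg_QZ\prec2^{-j}$. Applied to $\varphi=(u-\avg_Qu)\one_Q/\|\one_Q\|_1$, it gives $\Cov_Q(u,Z)\prec2^{-j}(\Var_Qu)^{1/2}$. By \eqref{e:wick}, $\avg_Q(Z^2-b)\prec2^{-j/2}$. By \eqref{e:prod}, $\Cov_Q(v,Z)\prec2^{-j(\alpha-\ka)}$.

Outside an event of the stated probability, we therefore have for all $Q\in\Qq_j$
\begin{align*}
\Var_QX&=\Var_QZ+\Var_Q(u+v)+2\Cov_Q(u+v,Z)\\
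&\ge\avg_Qb+\tfrac12\Var_Qu-2(\Var_Qu)^{1/2}-C\ \ge\ \avg_Qb-C.
\end{align*}
We conclude with the bound on $b-\cc$ in Proposition~\ref{p:wick}.
\end{proof}

\section{Stability and convergence in law}\label{s:stab}

We couple an unforced dynamics $\si$ and a dynamics $\si'$ with force $g$, started from arbitrary configurations. They use the same clocks, and at each ring the two new spins are coupled optimally. Primes refer to $\si'$. We set
\[
w=X'-X,\qquad\bar X=\tfrac12(X+X'),\qquad D=\{x:\si(x)\ne\si'(x)\},\qquad\chi=K\one_D,
\]
so that $\ga|w|\le2\chi$. A ring at $x$ produces a disagreement with probability
\[
\varpi(x)=\tfrac\ga2\big|F_\beta(X')-F_\beta(X)+\ga^2g\big|(x).
\]
For all forces below, $\ga^3|g|$ is small, so the resampling probabilities stay bounded away from $0$ and $1$. The \emph{cost} of the force is $\mathcal I_t=\int_0^t\|g\|_2^2$.

\begin{lemma}\label{l:girs}
There is a constant $C_1$ with the following property. Let $\P^0$ be the law of the unforced dynamics started from $\si'(0)$. For every functional $H\ge0$ of the path up to time $t$,
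\[
\E H(\si')\le(\E^0H^2)^{1/2}\big(\E e^{C_1\mathcal I_t}\big)^{1/4}.
\]
Up to time $t$, the law of $\si'$ is within $(\E e^{C_1\mathcal I_t}-1)^{1/2}$ of $\P^0$ in total variation.
\end{lemma}

\begin{proof}
At each ring, take the ratio of the forced to the unforced probability of the new spin of $\si'$. Let $\mathcal R_t$ be the product of these ratios. Then $1/\mathcal R$ is a mean-one martingale, and $\si'$ is unforced under $\tilde\P=\mathcal R_t^{-1}\P$.

A factor at $x$ has conditional second moment $1+O(\ga^6g(x)^2)$, because the first-order term vanishes. Since $\ga^{-2}\sum_x\ga^6g(x)^2\les\|g\|_2^2$, the process $\mathcal R^2e^{-C_1\mathcal I}$ is a supermartingale for large $C_1$. So $\tilde\E\mathcal R_t^2=\E\mathcal R_t\le(\E e^{C_1\mathcal I_t})^{1/2}$. Both claims follow from the Cauchy--Schwarz inequality.
\end{proof}

The two noises are close to each other.

\begin{lemma}\label{l:noise}
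Let $\|g\|_\infty\le L$ and $\ga^{1/2}\le t\le1$. If $\varphi$ is deterministic and $|\varphi_r|\le k_{t-r}(x-\cdot)$, then $\int_0^t\langle\varphi,d(W'-W)\rangle\prec\ga^{1/6}L^C$.
\end{lemma}

\begin{proof}
The difference $\si'-\si$ can change at $x$ only if $x\in D$ before or after the ring. So the quadratic variation is at most
\[
C\int_0^t\langle\varphi_r^2,\one_D+\varpi\rangle\,dr\les\int_0^t\frac{\|\chi_r\|_\infty+\|\varpi_r\|_\infty}{t-r+\ga^2}\,dr.
\]
The part $r\le\ga$ contributes $O(\ga^{1/2})$. Lemma~\ref{l:crude} gives $\|\varpi_r\|_\infty\prec\ga^{1/3}L^C$ for $r\ge\ga/2$.

Next, $d\chi=\ga^{-2}(K\varpi-\chi)dt+dm$, where $m(\cdot,x)$ is a martingale with jumps $O(\ga^2)$ and $d\langle m\rangle\les dt$. Hence $\int_{\ga/2}^re^{-(r-s)/\ga^2}dm_s\prec\ga$. Solving from time $\ga/2$ gives $\|\chi_r\|_\infty\prec\ga^{1/3}L^C$ for $r\ge\ga$. Since the integral in the statement has jumps $O(\ga)$, the Burkholder--Rosenthal inequality concludes the proof.
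\end{proof}

Let $\zeta(t)=\int_0^tP_{t-r}K\,d(W'-W)_r$ and $\tilde w=w-\zeta$. For $M\ge1$, we call the pair \emph{$M$-regular} on an interval $I\subset[0,1]$ if, on $I$,
\begin{equation}\label{e:reg}
\|X\|_\infty\vee\|X'\|_\infty\le\ga^{-1/30},\qquad\|\zeta\|_\infty\le\ga^{1/7},\qquad A+\cc-\bar X^2\le M+V
\end{equation}
for some $V$ with $\tn V_I\le\delta_0$. The norm $\tn\cdot_I$ is defined in Section~\ref{s:kernels}, and $\delta_0$ is a small constant fixed in the next proof. We write $[z]_G$ for the truncation of $z$ to $[-G,G]$.

\begin{lemma}\label{l:comp}
Let the pair be $M$-regular on $I=[s,s']$. Suppose that $g=-[\la w]_G$ on $I$, with $\la=L^6$ and $G\ge0$. Let $y\colon I\to(0,\ga^{-1/4}]$ be Lipschitz, with $\|\tilde w(s)\|_\infty\le y(s)$ and
\begin{equation}\label{e:ode}
y'\ge4My-\frac{y^3}{192}-\min\Big(\frac{\la y}4,\frac G2\Big)+2\ga^{1/14}.
\end{equation}
Then $\|\tilde w\|_\infty\le2y$ on $I$.
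\end{lemma}

\begin{proof}
By \eqref{e:X},
\begin{equation}\label{e:w}
\partial_t\tilde w=\Delta_\ga\tilde w+K\big(\ga^{-2}(F_\beta(X')-F_\beta(X)-w)+g\big).
\end{equation}
Use \eqref{e:taylor} and $\frac13(X'^3-X^3)=\bar X^2w+\frac1{12}w^3$, and then replace $w$ by $\tilde w$. This costs $O(\ga^{1/7-1/15})$, so
\[
\partial_t\tilde w=\Delta_\ga\tilde w+K\phi(\tilde w)+e,\qquad\phi(z)=(A+\cc-\bar X^2)z-\tfrac1{12}z^3-[\la z]_G,
\]
with $|e|\le\ga^{1/14}$. The map $z\mapsto z+\ga^2\phi(z)$ is odd and increasing for $|z|\le\ga^{-1/2}$, so the comparison principle applies in that range.

Let $h$ solve $\partial_th=\Delta_\ga h+K(Vh)$ with $h(s)=1$. By \eqref{e:prod} and \eqref{e:schauder}, $\sup_I|h-1|_\alpha\les\delta_0\sup_I|h|_\alpha$. We fix $\delta_0$ so that this forces $\frac12\le h\le2$. Then \eqref{e:ode} gives
\[
(\partial_t-\Delta_\ga)(yh)\ge yK(Vh)+2My-\frac{y^3}{96}-\min\Big(\frac{\la y}2,G\Big)+\ga^{1/14}\ge K\phi(yh)+|e|.
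\]
Hence $\pm\tilde w\le yh$.
\end{proof}

Taking $G=0$ and $y(t)=e^{4M(t-s)}\big(\|\tilde w(s)\|_\infty+2\ga^{1/14}(1+t-s)\big)$, we obtain the following for fixed $M$ and unforced pairs that are $M$-regular on $[s,s']$:
\begin{equation}\label{e:prop}
\|w(s)\|_\infty\to0\quad\Longrightarrow\quad\sup_{[s,s']}\|w\|_\infty\to0.
\end{equation}

\begin{lemma}\label{l:reg}
Fix $T\in(0,1)$, and allow constants to depend on $T$. There is $n_0$ such that the following holds if $n_0\le n\le L^4$ and $\|g\|_\infty\le n^{1/4}$. With probability at least $1-e^{-n}$, the pair is $(C\log n)$-regular on $[T,1]$ and $\sup_{[T,1]}|w|_\alpha\le n^C$.
\end{lemma}

\begin{proof}
Let $I=[T/2,1]$. Since $\|X\|_\infty\les\ga^{-\ka}\nn(X)$, Corollary~\ref{c:down} and \eqref{e:sup} show that with probability at least $1-e^{-4n}$,
\begin{equation}\label{e:good}
\sup_I\|X\|_\infty\le\ga^{-1/30},\qquad\nn(X(T/2))+\|\nn(X)\|_{L^{64}(I)}\le n^C.
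\end{equation}
By Lemma~\ref{l:girs}, $X'$ satisfies \eqref{e:good} with probability at least $1-e^{-2n+C\sqrt n}$. By Lemma~\ref{l:noise} and \eqref{e:sup}, $\sup_I\|\zeta\|_\infty\le\ga^{1/7}$ with probability at least $1-e^{-4n}$. We work on these three events.

By \eqref{e:taylor}, the source term to which $K$ is applied in \eqref{e:w} has $|\cdot|_{-\ka}$ norm at most $C(\nn(X)+\nn(X')+n)$. Duhamel's formula from time $T/2$, \eqref{e:smooth} and \eqref{e:schauder} give $|\tilde w|_\alpha\le n^C$ on $[T,1]$. Since $|\zeta|_\alpha\les\ga^{1/7-\alpha}$, the same holds for $w$. Consequently
\[
f:=\bar X^2-\cc=(X^2-\cc)+Xw+\tfrac14w^2\quad\text{satisfies}\quad|f|_{-\ka}\le n^C\nn(X).
\]

Let $j=\lceil C'\log n\rceil$ with $C'$ large, and let $\mathcal B$ be the set of $t\in[T,1]$ at which \eqref{e:nelson} fails. By Lemma~\ref{l:nelson} and Markov's inequality, $\mathcal B$ has measure at most $e^{-n}$ with probability at least $1-e^{-4n}$. We have $\avg_Q\bar X^2\ge\Var_QX+\Cov_Q(X,w)$. So for $t\notin\mathcal B$, \eqref{e:prod} shows that the average $E_jf$ of $f$ over the cells of $\Qq_j$ satisfies
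\[
E_jf\ge-C(j+1)-r,\qquad r:=2^{-j(\alpha-\ka)}n^C\nn(X).
\]
Set $V=E_jf-f+r$ off $\mathcal B$, and $V=-f$ on $\mathcal B$. Then $A-f\le C\log n+V$. Moreover, $|f-E_jf|_{-2\ka}\les2^{-j\ka}|f|_{-\ka}$. With H\"older's inequality on $\mathcal B$, this gives
\[
\tn V_{[T,1]}\le n^C\big(2^{-j\ka}+e^{-n/64}\big).
\]
The exponent $C$ here does not depend on $C'$. So the bound is at most $\delta_0$ if $C'$ and $n_0$ are large.
\end{proof}

\begin{proposition}\label{p:stab}
Let $g=0$, and suppose that $\si_\ga\tou u$ and $\si'_\ga\tou u$. Then $\sup_{[a,b]}\|w\|_\infty\to0$ in probability for all $0<a<b$.
\end{proposition}

\begin{proof}
Write
\[
(Z'-Z)(t,x)=\int_0^t\big\langle(k^{u'_\ga}_{t,r}-k^{u_\ga}_{t,r})(x,\cdot),dW\big\rangle+\int_0^t\big\langle k^{u'_\ga}_{t,r}(x,\cdot),d(W'-W)\big\rangle.
\]
The prefactor in \eqref{e:kdiff} is $O((t-r)/t)$, and it tends to $0$ for fixed $0<r<t$. Together with Lemma~\ref{l:noise}, this has two consequences.
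\begin{enumerate}
\item[(i)] For fixed $s>0$, we have $\E\|(Z'-Z)(s)\|_2^2\to0$.
\item[(ii)] For $t\ge\ga^{1/2}$, we have $(Z'-Z)(t,x)\prec1$. Using the supremum bound on $Z$ and $Z'$ at smaller times, $|(Z'-Z)^2(t)|_{-\ka}\prec\log^C(2/t)$ for all $t\le1$.
\end{enumerate}

Let bars denote averages of the two copies. Dropping the non-negative term $(\bar u_\ga+\bar v)^2$ from $\bar X^2$, we get
\[
\cc-\bar X^2\le V:=-\tfrac12\big(Z^{:2:}+Z'^{:2:}\big)+\tfrac14(Z'-Z)^2-2\bar Z(\bar u_\ga+\bar v).
\]
Let $\mathcal E_\tau$ be the event that both copies satisfy the conclusion of Proposition~\ref{p:v} and that $\tn V_{[0,\tau]}\le\delta_0$. When the first condition holds, (ii), \eqref{e:ubound}, \eqref{e:prod} and Proposition~\ref{p:wick} give $|V(t)|_{-\ka}\prec t^{-9/16}\log^C(2/t)$ for $t\le\tau$. Hence $\P[\mathcal E_\tau]\to1$ as $\tau\to0$, uniformly in $\ga$.

Fix $s\in(0,\tau)$. On $\mathcal E_\tau$, the norm $|(Z'-Z)(s)|_\alpha$ is tight, by \eqref{e:ubound} and Lemma~\ref{l:reg}. So (i) improves to $\|(Z'-Z)(s)\|_\infty\to0$ in probability on $\mathcal E_\tau$. Therefore $\|w(s)\|_\infty\le2s^{1/8}+o(1)$ there, in probability.

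The first two conditions in \eqref{e:reg} hold on $[s,1]$ with probability tending to $1$. So on $\mathcal E_\tau$, up to an event of vanishing probability, the pair is $(|A|+1)$-regular on $[s,\tau]$. This constant does not depend on $s$. Letting $s\to0$ slowly with $\ga$ and using \eqref{e:prop}, we find that $\|w(\tau)\|_\infty\to0$ in probability on $\mathcal E_\tau$.

Lemma~\ref{l:reg}, with $n$ large but fixed, and \eqref{e:prop} extend this to the supremum over $[\tau,1]$. Letting $\tau\to0$ proves the claim for $b\le1$. For larger $b$, restart at the times $\frac12,1,\frac32,\dots$, and use Lemma~\ref{l:reg} with $T=\frac14$ and \eqref{e:prop} each time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We may take $\nu$ small. Let $\si_\ga\tou u$, and let $\psi_i$ be any smooth functions with $u^{\psi_i}\to u$. Let $X^i_\ga$ start from the configurations that Lemma~\ref{l:attain} provides for $\psi_i$. By \eqref{e:convert}, the theorem of \cite{MW} applies to $X_\ga^i$. So its law converges to the law $\bQ_i$ of the solution started from $\psi_i$.

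Let $\operatorname{dist}$ be the Prokhorov distance for the complete Skorokhod metric on $\mathcal D([a,b],\Cc^{-\nu})$. We claim that
\begin{equation}\label{e:cauchy}
\lim_{i\to\infty}\limsup_{\ga\to0}\operatorname{dist}(\operatorname{law}X_\ga,\bQ_i)=0.
\end{equation}
Otherwise we could let $i\to\infty$ slowly along a subsequence of $\ga$, and obtain configurations $\si'_\ga\tou u$ whose laws stay at positive distance from that of $X_\ga$. This contradicts Proposition~\ref{p:stab} and \eqref{e:convert}.

By \eqref{e:cauchy}, the $\bQ_i$ form a Cauchy sequence, and $\operatorname{law}X_\ga$ converges to their limit. This limit is carried by continuous paths and is consistent in $[a,b]$. It depends neither on the choice of $\si_\ga$ nor on that of $\psi_i$, and we call it $\bQ^u$. By Lemma~\ref{l:attain}, it is defined for all $u\in\Uu$. We have thus extended the map $u^\psi\mapsto\bQ^{u^\psi}$ from a dense set by taking limits, so the extension is continuous and unique.

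We turn to injectivity. The field $Z$ is centred, and $|v(t)|_{-\ka}\prec t^{-3}$ by Corollary~\ref{c:down}. By Proposition~\ref{p:v} and \eqref{e:dual}, for a trigonometric polynomial $\varphi$,
\[
|\E\langle X_\ga(t)-u_\ga(t),\varphi\rangle|\le t^{1/8}\|\varphi\|_1+C\exp(-t^{-\delta})\|\varphi\|_{\Cc^1}.
\]
Corollary~\ref{c:down} gives uniform integrability, so the bound passes to the limit. It then extends to smooth $\varphi$. Suppose that $\bQ^u=\bQ^{u'}$, and take for $\varphi$ a mollifier of width $t^5$. With the H\"older bound in \eqref{e:ubound}, we get $\|u(t)-u'(t)\|_\infty\to0$ as $t\to0$. Hence $u=u'$ by contraction.

If $X_\ga$ converges, then all limit points $u$ of $u_\ga$ have the same $\bQ^u$. So there is only one, and $\si_\ga\tou u$ by Lemma~\ref{l:u}.

For the last assertion, it remains to show that $\sup_{t\le s}\|X_\ga-u_\ga\|_{\Cc^{-\nu}}\to0$ in probability as $\ga\to0$ and then $s\to0$. We have
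\[
X_\ga-u_\ga=v+Z^0-\int_0^tP_{t-r}K(qZ)\,dr.
\]
Proposition~\ref{p:v} handles $v$. By \cite[Proposition 5.4]{MW}, $Z^0$ is tight in $\mathcal D(\mathbb R_+,\Cc^{-\nu})$ with continuous limit points. That result uses only the boundedness of the jump rates (see the beginning of \cite[Section 6]{MW}), so it holds for all initial data. Finally, $P_{t-r}K$ is an average of translations, hence a contraction of $\Cc^{-\nu}$, and $\|qZ(r)\|_{\Cc^{-\nu}}\prec r^{-1+\nu/4}$ by Lemma~\ref{l:lin} and \eqref{e:convert}.
\end{proof}

\section{Convergence of the transition probabilities}\label{s:llt}

We now use the force to make the two configurations equal. Suppose that $g=-\la w$, where $\ga^2\la$ is smaller than the minimum of $F_\beta'$ on $[-\ga^{-1},\ga^{-1}]$. This minimum is bounded below. Since $\tanh a-\tanh b\le2\tanh\frac{a-b}2$ for $a\ge b$, we have $\varpi\le\tanh(\beta z)-\ga^2\la z$ with $z=\ga|w|/2$. The right-hand side is increasing in $z\in[0,1]$, and $z\le\chi$. Therefore
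\begin{equation}\label{e:varpi}
\varpi\le(\beta-\ga^2\la)\chi-\delta\chi^3.
\end{equation}
We will also use that $\sum_x\chi(x)=|D|$.

\begin{proposition}\label{p:fine}
Fix $t\in(0,1]$, and allow constants to depend on $t$.

\textup{(a)} If $\si_\ga\tou u$ and $\si'_\ga\tou u$, then $\|S_t(\si_\ga,\cdot)-S_t(\si'_\ga,\cdot)\|_{\rm TV}\to0$.

\textup{(b)} There is $n_0$ such that for $n_0\le n\le L^4$, all $\si,\si'$ and all sets $B$ of configurations,
\[
S_t(\si,B)\le2e^{-n}+e^{C\sqrt n}S_t(\si',B)^{1/2}.
\]
\end{proposition}

\begin{proof}
Let $T=t/4$, $\la=L^6$, and $M=C\log n$ as in Lemma~\ref{l:reg}. Let $y_0\ge\ga^{1/14}$ be such that $G:=100y_0(M+1/T)\le n^{1/4}$. Take $g=0$ before time $2T$ and $g=-[\la w]_G$ afterwards. With probability at least $1-e^{-n}$, the pair is $M$-regular on $[T,1]$.

Suppose that this is the case and that $\|\tilde w(2T)\|_\infty\le y_0$. The function
\[
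y(s)=\max\big(y_0(3T-s)/T,\ G/(4\la)\big)
\]
satisfies \eqref{e:ode} on $[2T,1]$, because $y\le y_0$ and the minimum in \eqref{e:ode} is at least $G/16$. So $\|w\|_\infty\le G/\la$ on $[3T,1]$, and the truncation is inactive there.

While the truncation is inactive, \eqref{e:varpi} shows that the drift of $|D|$ is at most $(\cc+A-\la)|D|$. We apply optional stopping to $e^{(\la-\cc-A)s}|D_s|$, from time $3T$ until the truncation first becomes active. This gives
\begin{equation}\label{e:coal}
\P\big[M\text{-regular},\ \|\tilde w(2T)\|_\infty\le y_0,\ \si(t)\ne\si'(t)\big]\le|\Lambda|\,e^{(\cc+A-\la)T}\le e^{-L^5}.
\end{equation}

For (a), fix $n$ and a small $y_0>0$. By Proposition~\ref{p:stab}, $\|\tilde w(2T)\|_\infty\le y_0$ with probability tending to $1$. By \eqref{e:coal} and Lemma~\ref{l:girs}, the upper limit of the total variation distance is at most $e^{-n}+(e^{4C_1G^2}-1)^{1/2}$. Let $y_0\to0$ and then $n\to\infty$.

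For (b), note that $y(s)=48\sqrt M+(\ga^{1/10}+(s-T)/192)^{-1/2}$ satisfies \eqref{e:ode} with $G=0$. If the pair is $M$-regular, then $y(T)\ge\|\tilde w(T)\|_\infty$, and hence $\|\tilde w(2T)\|_\infty\le C\sqrt{\log n}$. Take this bound as $y_0$. Then $G\les\log^{3/2}n$, which is admissible for large $n_0$. By \eqref{e:coal}, $\si(t)=\si'(t)$ with probability at least $1-2e^{-n}$. Lemma~\ref{l:girs} concludes the proof.
\end{proof}

Part (b) is too weak for sets of probability below $e^{-L^4}$. For those we can afford to lose powers of $L$, so that $\cc$ may be treated as an error. We start with the last microscopic unit of time.

\begin{lemma}\label{l:micro}
If $\si$ and $\si'$ differ exactly on $D$ and $0\le f\le1$, then $(S_{\ga^2}f(\si))^2\le C^{|D|}S_{\ga^2}f(\si')$.
\end{lemma}

\begin{proof}
Rescale time to $[0,1]$, so that the flip rates $c(\si,x)$ lie in $[\delta,1]$. Under a reference measure, let the path $\eta$ start from $\si$ and flip each site at rate one. Let $N_x$ be the number of flips at $x$. The Glauber dynamics has density
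\[
\mathcal L(\eta)=\prod_{\text{flips }(s,x)}c(\eta_{s-},x)\,\exp\int_0^1\sum_x\big(1-c(\eta_s,x)\big)ds.
\]
Let $\eta'$ start from $\si'$ and have the same flips, plus one flip at an independent uniform time at each $x\in D$. Then $\eta'_1=\eta_1$, and the two paths always agree off $D$.

Adding a uniform point to a rate-one Poisson process on $[0,1]$ biases it by its number of points. With $m=\prod_{x\in D}(N_x+1)$, we thus have $\E[\mathcal L(\eta')f(\eta_1')/m]\le S_{\ga^2}f(\si')$. By the Cauchy--Schwarz inequality, it remains to bound $\E[m\mathcal L(\eta)^2/\mathcal L(\eta')]$ by $C^{|D|}$.

Write $c$ and $c'$ for the rates along $\eta$ and $\eta'$, and let $\tilde c=(1+\one_D)c^2/c'$. Since $N_x+1\le2^{N_x}$,
\[
\frac{m\mathcal L(\eta)^2}{\mathcal L(\eta')}\le\delta^{-|D|}\Big(\prod_{\text{flips of }\eta}\tilde c\Big)e^{\int\sum(1-\tilde c)}\cdot e^{\int\sum(\tilde c-2c+c')}.
\]
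Conditionally on the added times, the product times the first exponential is a density and has mean one. Finally, $\tilde c-2c+c'=(c-c')^2/c'+\one_Dc^2/c'\les K\one_D+\one_D$, which sums to $O(|D|)$.
\end{proof}

\begin{proposition}\label{p:coarse}
There is $s>0$ such that for every $T\in(0,1]$, all small $\ga$, and all $\si,\si',B$,
\[
S_T(\si,B)\le e^{C(T)L^3}S_T(\si',B)^s.
\]
\end{proposition}

\begin{proof}
We use the force $g=-\la(t)w$ and a weight $a(t)$, where
\[
\la(t)=\frac{6t}{T(T-t)},\qquad a(t)=C_2\la(t)^{3/2}.
\]
We run the coupling until the time $T'$ at which $\la=\vartheta\ga^{-2}$. The large constant $C_2$ and the small constant $\vartheta$ will not depend on $T$. Note that $T-T'\ge\ga^2$.

Let $z=\chi/\ga$, so that $|w|\le2z$, and let $Y=\langle z,1\rangle=\ga^{-1}\eps^2|D|$. The jumps of $aY$ are at most $1$ if $\vartheta$ is small. By \eqref{e:varpi} and the bound $e^r-1\le r+r^2$ for $|r|\le1$, the drift of $\exp(aY+C_1\mathcal I)$, divided by its value, is at most
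\begin{equation}\label{e:drift}
\big\langle1,\ \big(a'+a(CL-\la)+C\ga a^2\big)z-\delta az^3+4C_1\la^2z^2\big\rangle.
\end{equation}
Choose $C_2$ so that $4C_1\la^2z^2\le\frac14a\la z+\frac\delta2az^3$ for all $z\ge0$. Then choose $\vartheta$ so that $C\ga a\le\la/4$ up to time $T'$. Maximising over $z$, we bound \eqref{e:drift} by $Ca\,m_+^{3/2}$, where
\[
m=\frac{a'}a+CL-\frac\la2=\frac3{2t}+\frac3T+CL-\frac3{2(T-t)}.
\]
If $m>0$, then $(T-t)^{-1}\le C(T)L$. In that case $a\le C(T)(tL)^{3/2}$ and $a\,m^{3/2}\le C(T)L^3$. Since $a(0)=0$, we obtain
\[
\E\exp\big(a_0|D_{T'}|+C_1\mathcal I_{T'}\big)\le e^{C(T)L^3},\qquad a_0=\tfrac12C_2\vartheta^{3/2}.
\]

Let $\varphi=S_{T-T'}\one_B$. Choose $s\le\frac14$ with $C^{2s}\le e^{a_0}$, where $C$ is the constant of Lemma~\ref{l:micro}. That lemma gives $\varphi(\si(T'))\le\varphi(\si(T'))^{2s}\le e^{a_0|D_{T'}|/2}\varphi(\si'(T'))^s$. The Cauchy--Schwarz inequality, Lemma~\ref{l:girs} and Jensen's inequality now yield
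\[
S_T(\si,B)\le e^{C(T)L^3}\big(S_{T'}\varphi^{4s}(\si')\big)^{1/4}\le e^{C(T)L^3}S_T(\si',B)^s.\qedhere
\]
\end{proof}

\begin{proposition}\label{p:ultra}
For every $t_0>0$, there are $C$ and $\delta$ such that for small $\ga$ and all $t\ge t_0$,
\[
C^{-1}\le p^\ga_t\le C,\qquad|\partial_tp_t^\ga|\le C,\qquad|p^\ga_t-1|\le Ce^{-\delta t}.
\]
\end{proposition}

\begin{proof}
Fix $t\le1$ and write $\pi_\ga(B)=e^{-n}$. Average over $\si'\sim\pi_\ga$ in Proposition~\ref{p:fine}(b) if $n_0\le n\le L^4$, and in Proposition~\ref{p:coarse} if $n>L^4$. The case $n<n_0$ is trivial. In all cases, Jensen's inequality gives
\[
S_t(\si,B)\le C(t)\,\pi_\ga(B)^{s/2}.
\]
Taking $B=\{p^\ga_t(\si,\cdot)>R\}$, we get $\pi_\ga(B)\le(C(t)/R)^{1/(1-s/2)}$. For an integer $m>2/s$, the operator $S_t$ is therefore bounded from $L^m(\pi_\ga)$ to $L^\infty$, uniformly in $\ga$. By symmetry and the Riesz--Thorin theorem, it is bounded from $L^a$ to $L^b$ whenever $\frac1a-\frac1b=\frac1m$. So $S_{mt}$ is bounded from $L^1$ to $L^\infty$. Since $m$ does not depend on $t$, this gives the upper bound at arbitrarily small times.

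For the lower bound, let $B=\{p^\ga_t(\si',\cdot)\le\eta\}$, so that $S_t(\si',B)\le\eta$. Averaging Proposition~\ref{p:fine}(b) over $\si\sim\pi_\ga$ gives $\pi_\ga(B)\le2e^{-n}+e^{C\sqrt n}\eta^{1/2}$. This is at most $\frac14$ for suitable fixed $n$ and $\eta$, and then $p^\ga_{2t}\ge\eta^2/2$.

Both bounds persist at later times by the semigroup property. The lower bound is Doeblin's condition, which together with the upper bound gives the exponential decay. Finally, $p^\ga_t(\si,\si')$ is the scalar product in $L^2(\pi_\ga)$ of $p^\ga_r(\si,\cdot)$ and $S_{t-2r}p^\ga_r(\si',\cdot)$. With $r=t_0/4$, the spectral theorem bounds its time derivative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:llt}]
We view $X$ as an element of $\Cc^{-2\ka}$. By stationarity and Corollary~\ref{c:down}, $|X|_{-\ka}\prec1$ under $\pi_\ga$. So the laws of $X$ are tight, by \eqref{e:convert}. Along a subsequence, Skorokhod's representation theorem lets us assume that $X\to\psi$ and that $|X|_{-\ka}$ is bounded, almost surely. By Lemma~\ref{l:sub},
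\begin{equation}\label{e:skor}
\si\tou u^\psi\quad\text{almost surely}.
\end{equation}
By Theorem~\ref{t:main}, the law of $\psi$ is invariant for \eqref{e:SPDE}, and hence equals $\mu$. This recovers the convergence of Gibbs measures proved in \cite{HI}.

Fix $t>0$, and let $\si_\ga\tou u$ and $\si'_\ga\tou u'$. For $\eta\sim\pi_\ga$, consider the triple
\[
\big(\ga^{-1}K\eta,\ p^\ga_t(\si_\ga,\eta),\ p^\ga_t(\si'_\ga,\eta)\big).
\]
Its law is tight by Proposition~\ref{p:ultra}. Pass to a subsequence along which this law converges to some $m$, and along which, for each integer $R$, its restriction to the event $|\ga^{-1}K\eta|_{-\ka}\le R$ converges to some $m_R$. Then $m_R$ increases to $m$.

Take two points in the support of $m_R$ with the same first coordinate $\psi$. They are limits of values of the triple at configurations $\eta_\ga$ and $\tilde\eta_\ga$ in that event. By Lemma~\ref{l:sub}, $\eta_\ga\tou u^\psi$ and $\tilde\eta_\ga\tou u^\psi$. By symmetry and Propositions~\ref{p:fine}(a) and~\ref{p:ultra},
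\[
\max_\si|p^\ga_t(\si,\eta_\ga)-p^\ga_t(\si,\tilde\eta_\ga)|\le2\|p^\ga_{t/2}\|_\infty\|S_{t/2}(\eta_\ga,\cdot)-S_{t/2}(\tilde\eta_\ga,\cdot)\|_{\rm TV}\to0.
\]
So the two points coincide. Hence $m$ is the law of $(\psi,f(\psi),f'(\psi))$, where $\psi\sim\mu$ and $f,f'$ are bounded measurable functions.

For bounded continuous $H$, the expectation of $H(\ga^{-1}K\eta)\,p^\ga_t(\si_\ga,\eta)$ equals $\E H(X_\ga(t))$. By Theorem~\ref{t:main}, $f$ is therefore the density $f^u_t$ of $X(t)$ under $\bQ^u$. Likewise, $f'=f^{u'}_t$. Consequently
\[
p^\ga_{2t}(\si_\ga,\si'_\ga)=\sum_\eta p^\ga_t(\si_\ga,\eta)p^\ga_t(\si'_\ga,\eta)\pi_\ga(\eta)\longrightarrow\int f^u_tf^{u'}_t\,d\mu=p_{2t}(u,u').
\]
The limit does not depend on the subsequence. Continuity in $(u,u')$ follows from Lemma~\ref{l:attain} by a diagonal argument. Proposition~\ref{p:ultra} gives positivity, joint continuity and the uniformity in $t\ge t_0$.
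\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:mix}]
(a) Apply \eqref{e:skor} to two independent samples $\si,\si'$ of $\pi_\ga$. By Theorem~\ref{t:llt}, $p_t^\ga(\si,\si')\to p_t(u^\psi,u^{\psi'})$ almost surely and boundedly. Test this against bounded continuous functions of the two fields and use Theorem~\ref{t:main}. It follows that $p_t(u^\psi,u^{\psi'})$ is the kernel of the semigroup of \eqref{e:SPDE} on $L^2(\mu)$. This semigroup is thus self-adjoint and Hilbert--Schmidt, and
\[
\operatorname{Tr}S_{2t}=\E\,p^\ga_t(\si,\si')^2\longrightarrow\iint p_t(u^\psi,u^{\psi'})^2\,\mu(d\psi)\mu(d\psi'),
\]
which is its trace at time $2t$. This holds for all $t>0$. By the continuity theorem for Laplace transforms, the eigenvalue counting measures converge vaguely, and so each eigenvalue converges.

(b) The preceding proof of Theorem~\ref{t:llt} shows that $\|S_t(\si_\ga,\cdot)-\pi_\ga\|_{\rm TV}\to\frac12\|f^u_t-1\|_{L^1(\mu)}$ whenever $\si_\ga\tou u$. By Lemmas~\ref{l:u} and~\ref{l:attain}, the maxima converge to $d(t)$.

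By Proposition~\ref{p:ultra}, $d$ is continuous, is smaller than $1$, and tends to $0$. Doeblin's condition also gives $d(t+r)\le(1-\delta(r))d(t)$ for every $r>0$. The distance for $S_t$ is at least $\frac12e^{-t\,\mathrm{gap}}$, and the spectral gaps converge by (a). So $d$ is positive and strictly decreasing. Finally, $d(t)\to1$ as $t\to0$, because the solution started from $0$ is continuous at time $0$ and $\mu(\{0\})=0$.
\end{proof}

\section{Some bounds on the kernels}\label{s:kernels}

Let $\nabla$ be the lattice gradient, made of difference quotients with step $\eps$. For an interval $I\subset[0,1]$, set
\[
\tn f_I=\Big(\int_I\big(t^{5/8}|f(t)|_{-2\ka}\big)^{32}dt\Big)^{1/32}.
\]

\begin{lemma}
For $0\le s\le t\le1$ and fixed $a,\nu\in[0,1)$,
\begin{gather}
\|k_t\|_2^2\le\|k_t\|_\infty\les(t+\ga^2)^{-1},\label{e:k}\\
|P_tf|_a+|P_tKf|_a\les(t+\ga^2)^{-(a+\nu)/2}|f|_{-\nu},\label{e:smooth}\\
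\Big|\int_s^tP_{t-r}Kf(r)\,dr\Big|_\alpha\les t^{1/4}\tn f_{[s,t]},\label{e:schauder}\\
\cc=2\int_0^1\|k_r\|_2^2\,dr+O(1).\label{e:c}
\end{gather}
\end{lemma}

\begin{proof}
Let $\ell_n=\ga\sqrt{n+1}\wedge1$. We claim that for $n\ge1$, the kernel of $K^n$ satisfies $\|K^n\|_\infty\les\ell_n^{-2}$ and $\|\nabla K^n\|_1\les\ell_n^{-1}$. For $n=1$, this follows from the regularity of $\KK$.

In general, $\ka_\ga$ dominates a fixed multiple of the uniform law on a lattice square of side $m\asymp\ga^{-1}$. On $\mathbb Z$, the $i$-fold convolution of the uniform law on $m$ consecutive points is log-concave, with maximum $O(1/(m\sqrt i))$. So the $\ell^1$ norm of its increments is $O(1/(m\sqrt i))$, and its periodisation is $O(1/(m\sqrt i)+1/N)$. Condition on the binomial number $i$ of uniform steps among the first $n-1$, and use the last step if $i=0$. Averaging over $i$ proves the claim.

The claim implies $|K^nf|_a\les\ell_n^{-a-\nu}|f|_{-\nu}$ for all $n\ge0$. For $n\le1$ this follows from the definitions. For $n\ge2$, apply \eqref{e:dual} to one half of the factors and the gradient bound to the other half.

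Now $P_t$ is the average of $K^n$ over a Poisson variable $n$ of mean $t/\ga^2$, and $\E\ell_n^{-2}\les(t+\ga^2)^{-1}$. Jensen's inequality gives \eqref{e:k} and \eqref{e:smooth}. H\"older's inequality then gives \eqref{e:schauder}, since $1-\frac58-\frac{\alpha+2\ka}2-\frac1{32}=\frac14$.

Finally, let $\theta_\omega=\ga^{-2}(1-\hat K(\omega))$. By Parseval's identity,
\[
2\int_0^1\|k_r\|_2^2\,dr=\frac12+\cc-\frac14\sum_{\omega\ne0}|\hat K(\omega)|^2\frac{e^{-2\theta_\omega}}{\theta_\omega}.
\]
The sum is bounded, because $\theta_\omega\ge\delta(|\omega|^2\wedge\ga^{-2})$ by \cite[Lemma 8.2]{MW}.
\end{proof}

\appendix
\section{Discrete Besov norms}\label{s:besov}

Define $J$ by $\ga\le2^{-J}<2\ga$. For $0\le j\le J$, let $\Qq_j$ be the partition of $\Lambda$ induced by the $4^j$ dyadic squares of $[-1,1)^2$. Let $\Qq_{J+1}$ be the partition into points. We write $\avg_Q$ for the average over $Q$, and $E_j$ for the operator that averages over each cell of $\Qq_j$. For $a,\nu\in(0,1)$, set
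\[
|f|_{-\nu}=\max_{0\le j\le J+1}2^{-j\nu}\|E_jf\|_\infty,\qquad|f|_a=\|f\|_\infty+\max_{x,y}\frac{|f(x)-f(y)|}{(|x-y|+\ga)^a},
\]
and let $|f|_0=\|f\|_\infty$.

\begin{lemma}
Let $0<\nu<a<1$. For $Q\in\Qq_j$,
\begin{equation}\label{e:prod}
|\Cov_Q(f,g)|\les2^{-j(a-\nu)}|f|_{-\nu}|g|_a,\qquad|fg|_{-\nu}\les|f|_{-\nu}|g|_a.
\end{equation}
For $0<\ell\le1$,
\begin{equation}\label{e:dual}
|\langle f,\varphi\rangle|\les\ell^{-\nu}|f|_{-\nu}\big(\|\varphi\|_1+\ell\|\nabla\varphi\|_1\big).
\end{equation}
The trigonometric extension of $f$ satisfies
\begin{equation}\label{e:convert}
\|f\|_{\Cc^{-\nu}}\les|f|_{-\nu}\les\|f\|_{\Cc^{-\nu}}+\ga^\nu\|f\|_\infty.
\end{equation}
\end{lemma}

\begin{proof}
Let $d_i=E_{i+1}-E_i$. Then $\|d_if\|_\infty\les2^{i\nu}|f|_{-\nu}$ and $\|d_ig\|_\infty\les2^{-ia}|g|_a$. The identity $E_j(fg)-E_jf\,E_jg=\sum_{i=j}^JE_j(d_if\,d_ig)$ gives \eqref{e:prod}.

The bound \eqref{e:dual} is immediate for $\ell<\ga$. Otherwise, choose $j\le J$ with $2^{-j}\asymp\ell$ and write
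\[
\langle f,\varphi\rangle=\langle E_jf,\varphi\rangle+\sum_{i=j}^J\langle d_if,\varphi-E_i\varphi\rangle.
\]
Then use the Poincar\'e inequality $\|\varphi-E_i\varphi\|_1\les2^{-i}\|\nabla\varphi\|_1$.

Let $f_k$ be the $k$-th Littlewood--Paley block of the extension of $f$. For $2^k\le N/4$, its values are lattice pairings of $f$ with kernels that satisfy $\|\varphi\|_1+2^{-k}\|\nabla\varphi\|_1\les1$. So $\|f_k\|_{L^\infty}\les2^{k\nu}|f|_{-\nu}$ by \eqref{e:dual}. The remaining non-zero blocks have $2^k\asymp\ga^{-2}$. Trigonometric interpolation has Lebesgue constant $O(L^2)$, so they are $O(L^2\ga^{-\nu}|f|_{-\nu})$. This proves the first inequality in \eqref{e:convert}.

For the second, let $Q\in\Qq_j$ with $j\le J$, and $\varphi=\one_Q/\|\one_Q\|_1$. Then $\|\nabla\varphi\|_1\les2^j$. For $k>j$, we may subtract from $\varphi$ its smooth Fourier cut-off to $|\omega|\le2^{k-1}$ without changing $\langle f_k,\varphi\rangle$. What remains has $L^1$ norm $O(2^{j-k})$. Hence $|\langle f_k,\varphi\rangle|\les2^{k\nu}(1\wedge2^{j-k})\|f\|_{\Cc^{-\nu}}$ for all $k$, and we sum over $k$. The level $j=J+1$ is bounded by $C\ga^\nu\|f\|_\infty$.
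\end{proof}

\end{document}
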